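# Approximating Cumulative Pebbling Cost within a Polynomial Factor is NP-Hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** The cumulative pebbling cost $\mathsf{cc}(G)$ of a directed acyclic graph (DAG) $G$ is the least total number of pebbles, summed over all rounds, used by a parallel black pebbling of $G$. It governs the amortized cost of evaluating the data-independent memory-hard function built on $G$. Blocki, Lee and Zhou proved that approximating $\mathsf{cc}(G)$ within any constant factor is Unique Games hard. We prove that, for an absolute constant $\delta>0$, it is NP-hard to approximate $\mathsf{cc}(G)$ within a factor of $N^\delta$ on DAGs with $N$ nodes, even with indegree two and a single sink. A factor of $N$ is trivial to achieve, so this is best possible up to the value of $\delta$. The reduction is deterministic and uses neither the Unique Games Conjecture nor the PCP theorem. Along the way, we construct a hash tree with a logarithmic-length key that is binding against an adversary confined to polynomially short lists.

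## 1 Introduction

The black pebbling game models the memory used by a computation whose data dependencies form a fixed DAG $G$. A pebble marks a value that is currently stored, and a value can be computed once all of its parents are stored. In the parallel game, any number of values may be computed in one round. Alwen and Serbinenko [3] proposed charging for every pebble in every round. The resulting optimum $\mathsf{cc}(G)$ measures the space-time cost per instance when many instances are evaluated together.

Every DAG with $N$ nodes has $N\le \mathsf{cc}(G)\le N^2$, so a factor-$N$ approximation requires no work. This paper concerns the following question.

> *Can $\mathsf{cc}(G)$ be approximated in polynomial time within a polylogarithmic factor, or even within $N^{o(1)}$?*

**Cumulative Pebbling Complexity in Cryptography.** In the parallel random oracle model, a lower bound on $\mathsf{cc}(G)$ gives a lower bound on the cumulative memory needed to evaluate the memory-hard function defined by $G$ [3]. Designers of password hashing schemes therefore look for graphs of constant indegree and large cost. The optimum is $\Omega(N^2/\log N)$ [2] and $O(N^2\log\log N/\log N)$ [1], but bounds for individual candidates are obtained by separate analyses. An approximation algorithm would offer a general way to compare them.

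Blocki and Zhou [6] showed that computing $\mathsf{cc}(G)$ exactly is NP-hard. Blocki, Lee and Zhou [5] showed that every constant-factor approximation is Unique Games hard. A proof of the Unique Games Conjecture was announced by OpenAI in 2026 (see [8]). Granting it, the theorem of [5] becomes NP-hardness for every constant factor. We know of no earlier hardness result for $\mathsf{cc}$ with a factor that grows with $N$.

### 1.1 Our Contributions

We answer the question in the negative, unless $\mathsf P=\mathsf{NP}$.

**Theorem 1.** *For some absolute constant $\delta>0$, it is NP-hard to approximate $\mathsf{cc}(G)$ within a factor of $N^\delta$ on DAGs with $N$ nodes, indegree two and a single sink. (See Theorem 14.)*

Our $\delta$ is very small, and we have not tried to optimize it. The only hardness result we use is the NP-completeness of positive 1-in-3 SAT.

### 1.2 Technical Ingredients

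The gap in [5] comes from Svensson's constant-factor hardness for DAG vertex deletion [22]. We take a different route, with three ingredients.

#### 1.2.1 Technical Ingredient 1: Class Sequencing

Suppose that partially ordered tasks each need an expensive resource, and that tasks performed simultaneously can share it. We show that pebbling captures this scheduling problem up to a factor of $10$.

We then turn a formula into a partial order, using series composition for OR and disjoint union for AND. The difficulty is that a schedule must pass through every alternative of an OR, including the false ones. We therefore use formulas whose alternatives are field elements and whose atoms say that an affine form lies in a list. Translating a solution, together with its lists, produces other solutions, and these translates sweep out all the alternatives. Each level of the formula costs a polynomial factor in size, so the depth must be constant.

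#### 1.2.2 Technical Ingredient 2: Hash Trees with Short Keys

To obtain constant depth, we let a short value commit to a long vector. A random linear hash separates the members of a short list, provided the list does not depend on the key. In a hash tree this seems to require $\Omega(\log n)$ fresh key bits at every level, which would make the reduction superpolynomial.

Instead we run many copies of the tree, called lanes, and derive all their keys from one seed of $O(\log n)$ bits using a combinatorial design. At each level the lanes split into groups whose values depend on only a small part of the seed. This suffices for binding. Three applications reduce vectors of length $n+1$ to vectors of length $(\log\log n)^{o(1)}$.

#### 1.2.3 Technical Ingredient 3: An Additive Encoding

Finally, we replace each of these short vectors by a single field element. The vector is encoded as an additive function, and the value of this function at a random point serves as the commitment. Field automorphisms allow any coordinate to be recovered from two further values. All the checks have the translation symmetry required by the first ingredient.

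## 2 Related Work

Minimizing the peak number of pebbles is PSPACE-complete [15], and Demaine and Liu [10] proved additive inapproximability for that measure. These results do not concern cumulative cost.

**Sequencing.** Our scheduling problem is a weighted variant of precedence-constrained class sequencing, whose inapproximability was studied by Tovey [23] and by Correa, Fiorini and Stier-Moses [9]. It contains the shortest common supersequence problem, for which Jiang and Li [16] proved a $\log^{\Omega(1)}n$ lower bound unless NP has quasipolynomial-time algorithms. Covering all local views by a family of solutions is also the idea behind Feige and Kilian's hardness of coloring [12].

**Commitments and Proof Systems.** Hash trees are due to Merkle [18], and Kilian [17] used them to open a proof locally. Our key schedule is the Nisan–Wigderson construction [19] as used in Trevisan's extractor [24], with the weak designs of Raz, Reingold and Vadhan [20]. Iterating the dimension reduction follows the pattern of proof composition [4]. The additive encoding uses linearized polynomials, as Gabidulin codes do [13], and its checks resemble the Blum–Luby–Rubinfeld test [7].

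Known PCPs with polynomially small error use a growing number of queries [11]. Our systems have constant alternation depth, but they are not constant-query PCPs, and we make no claim about the sliding scale conjecture.

## 3 Preliminaries

We write $[k]=\{1,\dots,k\}$, and $\log$ has base two. The integer $n$ is the size of the input instance and is assumed to be sufficiently large. Throughout,
$$K=2n^7,\qquad L=n^{10},$$
and $\mathbb F$ is a finite field with $L^{30}\le|\mathbb F|\le L^{31}$, to be chosen in Section 5.

**Graph Pebbling.** A pebbling of $G$ is a sequence of node sets $P_0=\emptyset,P_1,\dots,P_T$ in which every node of $P_t\setminus P_{t-1}$ has all its parents in $P_{t-1}$, and every sink belongs to some $P_t$. Its cost is $\sum_t|P_t|$, and $\mathsf{cc}(G)$ is the minimum cost.

**Definition 2 (Class Sequencing).** An instance is a finite poset $\Pi$ in which each element carries a *letter*. Each letter $\sigma$ has a positive integer weight $\mathrm{wt}(\sigma)$, written in unary. A *schedule* is a strictly increasing map from $\Pi$ to a totally ordered set of times. Its cost is the sum, over letters $\sigma$, of $\mathrm{wt}(\sigma)$ times the number of distinct times given to elements carrying $\sigma$. The minimum cost is $\mathsf{seq}(\Pi)$.

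**Definition 3 (List System).** A list system of *dimension* $D$ has a set of *objects*, a nonempty set $\Omega$ of *keys*, and a rooted tree $T_\omega$ for each key $\omega$. Each node $x$ is labelled by an object $u(x)$. Each tree has a set of equations
$$z_1y_{x_1}[i_1]+z_2y_{x_2}[i_2]+z_3y_{x_3}[i_3]=c,\tag{1}$$
where $z_k,c\in\mathbb F$, $i_k\in[D]$, and $x_1,x_2,x_3$ lie on one root-to-leaf path. Repeated nodes and zero coefficients are allowed. Given a *list* $A_u\subseteq\mathbb F^D$ for each object, $T_\omega$ is *solvable* if there are vectors $y_x\in A_{u(x)}$ satisfying its equations.

**Definition 4 (Affine System).** An affine system also has objects, keys and trees, but its lists are subsets of $\mathbb F$. Each node holds one unknown in $\mathbb F$ and may carry *checks*
$$\Lambda(v_1,\dots,v_j)+c\in A_u .$$
Here $v_1,\dots,v_j$ are the unknowns on the path from the root to that node, and $\Lambda$ is a linear form. Every tree has at least one check. A tree is *solvable* if some values of its unknowns pass all its checks. The *form count* is the maximum, over objects $u$, of the number of distinct forms $\Lambda$ used with $A_u$ in the whole system. For this count, unknowns are identified by their depth.

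For either kind of system, the *depth* is the largest number of nodes on a root-to-leaf path. The *local size* is the largest number of nodes plus equations or checks in one tree. The system is

- *complete* if some lists of size at most $K$ make every tree solvable;
- *$\varepsilon$-sound* if, for all lists of size at most $L$, at most an $\varepsilon$ fraction of the trees are solvable.

The same lists are used for all keys. Every system below is written out explicitly and has total size polynomial in $n$.

## 4 Reduction

### 4.1 The Starting System

An instance of positive 1-in-3 SAT is a collection of triples of Boolean variables, called clauses. It is satisfiable if some assignment makes exactly one position of each clause true. Deciding this is NP-complete [21], [14, problem LO4]. By padding, assume that there are $n$ variables and at most $n$ clauses.

**Lemma 5.** *In polynomial time, such an instance can be turned into a list system of dimension $n+1$, depth $2$ and local size $O(n)$. The system is complete if the instance is satisfiable, and $(1/n)$-sound otherwise.*

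*Proof.* Fix $I\subseteq\mathbb F$ with $0\in I$ and $|I|=n^7$. There are two objects, $\mathsf{wit}$ and $\mathsf{axes}$, and the keys are $(\xi,\alpha,\beta)\in I^3$.

The root is labelled $\mathsf{wit}$. Its vector $y$ must satisfy $y[n+1]=\xi$, and $y[i]+y[j]+y[k]=1$ for each clause $(i,j,k)$. For each two positions of a clause, holding variables $i$ and $j$, add a child labelled $\mathsf{axes}$. Its vector $y'$ must satisfy $y'[1]=\alpha y[i]$ and $y'[2]=\beta y[j]$.

If $y^*$ is a satisfying assignment, take $A_{\mathsf{wit}}=\{y^*\}\times I$ and $A_{\mathsf{axes}}=(I\times\{0\})\cup(\{0\}\times I)$, padded with zeros. These lists solve every tree.

Suppose the instance is unsatisfiable. Any $y$ satisfying the clause equations is nonzero in two positions of some clause, since otherwise its support would give a satisfying assignment. Fix such a pair for each $y$. In a solution of a tree, $y$ and the vector $y'$ at the corresponding child determine $\xi$, $\alpha$ and $\beta$. So at most $L^2=n^{20}$ of the $n^{21}$ trees are solvable. ∎

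### 4.2 Reducing the Dimension

**Lemma 6.** *There is a constant $D^*$ with the following property. A list system of dimension $D^*\le D\le n+1$, depth $d$ and local size $s$ can be transformed in polynomial time into one of dimension $D'=\lfloor2^{5(\log\log D)^2}\rfloor$, depth at most $d+4$ and local size $O(sD')$. Completeness is preserved, and $\varepsilon$-soundness becomes $(\varepsilon+s/L)$-soundness.*

*Proof.* Let $m$ be the least integer with $m^m\ge D$. Then $m\le\log D$ and $m^m\le3mD$, so $m^{9m}\le L$. Put
$$t=20m,\qquad \ell=\lceil\log(tm)\rceil,$$
and let $q$ be the power of two in $[L^{1/m},2L^{1/m})$. Then $q\ge m^9$. For $D^*$ large enough,
$$L\le q^m\le L^2,\qquad m2^\ell\le\sqrt q,\qquad 2^{\ell^2}\le D'\le L.\tag{2}$$

**Lanes and groups.** Choose sets $B_1,\dots,B_m\subseteq[\ell]^2$, each the graph of a function $[\ell]\to[\ell]$, such that
$$\sum_{r'<r}2^{|B_r\cap B_{r'}|}\le3m\qquad\text{for every }r.$$
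For a random choice of $B_r$, each summand has expectation $(1+1/\ell)^\ell<3$. Hence the sets can be found one at a time by exhaustive search.

The set of *lanes* is $J=\{0,1\}^{[\ell]^2}$. We read the restriction $j|_{B_r}$ of a lane as a string in $\{0,1\}^\ell$. An *$r$-group* is a class of $2^\ell$ lanes that agree outside $B_r$. Within an $r$-group $\Gamma$, the strings $j|_{B_r}$ are distinct, whereas
$$W(r,\Gamma)=\{j|_{B_{r'}}:j\in\Gamma,\ r'<r\}$$
has at most $3m$ elements.

Fix $Q\subseteq\mathbb F$ of size $q$. A *seed* is a function $S:\{0,1\}^\ell\to Q$ drawn from a family of size $q^t\le L^{40}$ whose values are uniform and $t$-wise independent. For this family, evaluate the polynomials of degree less than $t$ over $\mathbb F_q$ at $2^\ell$ distinct points, and identify $\mathbb F_q$ with $Q$ as a set.

**The hash tree.** Write $y\in\mathbb F^D$, padded with zeros, on the leaves of the complete $m$-ary tree of height $m$. In lane $j$, leaf $i$ has value $h_j(i)=y[i]$. For a vertex $\nu$ of height $r\ge1$ with children $\nu_0,\dots,\nu_{m-1}$, define
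$$h_j(\nu)=\sum_{k=0}^{m-1}S(j|_{B_r})^k\,h_j(\nu_k),\qquad \mathbf c_j(\nu)=\big(h_j(\nu_0),\dots,h_j(\nu_{m-1})\big).\tag{3}$$

Each old object $u$ gives rise to three kinds of new objects. Each has an *intended value*, which is a linear function of $y$.

- The *root object* $(u,S)$ records the value of the root in every lane.
- The *path object* $(u,S,i)$ records a single leaf value $y[i]$. For every lane $j$ and proper ancestor $\nu$ of $i$, it also records $h_j(\nu)$, $\mathbf c_j(\nu)$ and the partial sums in (3).
- The *group object* $(u,\nu,\Gamma,\pi)$ records $(\mathbf c_j(\nu))_{j\in\Gamma}$. Here $\nu$ has height $r\ge 1$, $\Gamma$ is an $r$-group, and $\pi:W(r,\Gamma)\to Q$ is used in place of $S$. This is well defined because these values use only keys from heights below $r$.

Each intended value has $O(m^22^{\ell^2})$ coordinates, which is at most $D'$. We pad to length $D'$ and otherwise ignore the extra coordinates. By (2), there are polynomially many new objects.

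Given lists for the new objects, call a vector in the format of $(u,S,i)$ an *opening of $\rho\in\mathbb F^J$ at $i$* if the following hold.

1. In every lane it obeys (3), with correct partial sums. The entry of $\mathbf c_j(\nu)$ for the child on the path equals the value recorded for that child.
2. Its root values are $\rho$.
3. For every ancestor $\nu$ of height $r\ge1$ and every $r$-group $\Gamma$, its part $(\mathbf c_j(\nu))_{j\in\Gamma}$ occurs in the list of $(u,\nu,\Gamma,S|_{W(r,\Gamma)})$.

**The new trees.** The new keys are the pairs $(\omega,S)$. Start from $T_\omega$ and relabel each node $x$ by $(u(x),S)$. Then process each old equation (1) as follows.

- Below the deepest of $x_1,x_2,x_3$, attach a chain of three nodes labelled $(u(x_k),S,i_k)$ for $k=1,2,3$.
- Replace (1) by the same equation on the three recorded leaf values.
- Impose conditions 1 and 2 on the $k$th new node, with $\rho$ the vector at $x_k$. Because partial sums are recorded, each equation needs at most three terms.
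- For each instance of condition 3, attach a leaf below the chain, label it by the group object, and impose coordinatewise equality.

The bounds on depth and local size follow. For completeness, give each new object the image of $A_u$ under its intended linear function, and map solutions in the same way.

For soundness, fix new lists of size at most $L$.

**Claim 7.** *For each $u$, with probability at least $1-1/L$ over $S$, any two openings of the same $\rho$ at the same $i$ have the same leaf value.*

*Proof.* Fix a group object $(u,\nu,\Gamma,\pi)$, with $\nu$ of height $r$, and two vectors $\mathbf c,\mathbf c'$ in its list. Say that $j\in\Gamma$ *collides* if $\mathbf c_j\ne\mathbf c'_j$ but their hashes under the key $S(j|_{B_r})$ agree. For each lane, fewer than $m$ key values cause a collision. Any $t$ lanes of $\Gamma$ have independent keys. So the probability that at least $t$ lanes collide is at most
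$$(2^\ell m/q)^t\le q^{-10m}.$$

Take a union bound over all choices, whether or not $\pi$ agrees with $S$. There are at most $L$ vertices, $L$ groups per vertex, $q^{3m}$ functions $\pi$ and $L^2$ pairs. Their product is at most $q^{7m}$. Thus, except with probability $q^{-3m}\le1/L$, every such pair has fewer than $t$ colliding lanes.

Assume this, and consider two openings of $\rho$ at $i$ with different leaf values. In every lane they differ at the leaf and agree at the root, so every lane collides at some height. But at each of the $m$ heights, condition 3 shows that the fraction of colliding lanes is less than $t/2^\ell\le1/m$. This is a contradiction. ∎

For each $\rho$ in the list of $(u,S)$, define $y^{u,\rho}[i]$ to be the leaf value of some opening of $\rho$ at $i$, or $0$ if there is none. These vectors form a list $A_u^S$ of size at most $L$, which does not depend on $\omega$.

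For each $\omega$, all but an $s/L$ fraction of the seeds satisfy Claim 7 for every object in $T_\omega$. For such a seed, a solution of the new tree gives a solution of $T_\omega$ from the lists $A_u^S$: replace the vector $\rho$ at each old node $x$ by $y^{u(x),\rho}$. For each $S$, those lists solve at most an $\varepsilon$ fraction of the old trees. The lemma follows. ∎

### 4.3 Obtaining an Affine System

**Lemma 8.** *Let $p_1,\dots,p_D$ be distinct primes, $f=p_1\cdots p_D$, and $\mathbb F=\mathbb F_{p^f}$ for a prime $p$. A list system of dimension $D$, constant depth $d$ and local size $s$ can be transformed in polynomial time into an affine system of depth at most $d+12$, local size $O(s)$ and constant form count. Completeness is preserved, and $\varepsilon$-soundness becomes $(\varepsilon+O(s/L))$-soundness.*

*Proof.* Let $\phi_i(b)=b^{p^{f/p_i}}$, the automorphism with fixed field $\mathbb F_{p^{f/p_i}}$. Choose $\theta_i\in\mathbb F_{p^{p_i}}\setminus\mathbb F_p$. Then $\phi_j$ fixes $\theta_i$ exactly when $j\ne i$. Encode $y\in\mathbb F^D$ by the additive function
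$$\mathrm{Enc}_y(b)=\sum_{j}y[j]\,\phi_j(b).$$
Define a bijection $b_i:\mathbb F\to\mathbb F$ by $(\phi_i(\theta_i)-\theta_i)\,\phi_i(b_i(\tau))=\tau$. For $b=b_i(\tau)$ we have
$$\mathrm{Enc}_y(\theta_ib)-\theta_i\,\mathrm{Enc}_y(b)=y[i]\,\tau.\tag{4}$$

**The new system.** We name the new objects by their lists:
$$\mathsf{Tab}(u,b),\qquad \mathsf{Crd}(u,i,\tau),\qquad \mathsf{Lin}(i,\lambda),\qquad \mathsf{Eq}(\omega,E).$$
Here $u$ is an old object, $b,\tau,\lambda\in\mathbb F$, $i\in[D]$, and $E$ is an equation of $T_\omega$. A new key consists of $\omega$ and an *inner key* $(\mu,\tau,\tau',\lambda)\in\mathbb F^4$. Write $\tau''=\tau+\lambda\tau'$.

Each node $x$ of $T_\omega$ now holds an unknown $a_x$, its *handle*, with the check $a_x\in\mathsf{Tab}(u(x),\mu)$.

An *opening* of a handle $a$ at $(u,i)$ is a quadruple $(v,v',w',w'')$ satisfying the conditions below, where $b=b_i(\tau)$ and $w=v'-\theta_iv$. We call $w$ its *value*.

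- (a) $v\in\mathsf{Tab}(u,b)$, $\ v+a\in\mathsf{Tab}(u,b+\mu)$, $\ v'\in\mathsf{Tab}(u,\theta_ib)$ and $v'+a\in\mathsf{Tab}(u,\theta_ib+\mu)$.
- (b) $w\in\mathsf{Crd}(u,i,\tau)$, $\ w'\in\mathsf{Crd}(u,i,\tau')$ and $w''\in\mathsf{Crd}(u,i,\tau'')$.
- (c) $w''-w-\lambda w'\in\mathsf{Lin}(i,\lambda)$.

For each equation $E$ of the form (1), attach a chain of twelve unknowns below its deepest node. At the end of the chain, check that they form openings of $a_{x_k}$ at $(u(x_k),i_k)$ for $k=1,2,3$. Also check that their values satisfy

- (d) $z_1w_1+z_2w_2+z_3w_3-c\tau\in\mathsf{Eq}(\omega,E)$.

The nonzero coefficients in a check are either $\pm1$ or determined by the name of its object. For a given object there are therefore only constantly many forms, according to the type of check and the depths of its unknowns.

**Completeness.** Take
$$\mathsf{Tab}(u,b)=\{\mathrm{Enc}_y(b):y\in A_u\},\qquad \mathsf{Crd}(u,i,\tau)=\{y[i]\tau:y\in A_u\},$$
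and let all other lists be $\{0\}$. If a node had vector $y$, give it the handle $\mathrm{Enc}_y(\mu)$. Open this handle with
$$\big(\mathrm{Enc}_y(b),\ \mathrm{Enc}_y(\theta_ib),\ y[i]\tau',\ y[i]\tau''\big).$$
Additivity and (4) show that every check passes.

**Soundness.** Fix lists of size at most $L$. A *line* is an affine function $g:\mathbb F\to\mathbb F$. Call it *rich* for $(u,i)$ if $g(\tau)\in\mathsf{Crd}(u,i,\tau)$ for at least an $L^{-8}$ fraction of all $\tau$. The next two claims are proved in Appendix A. In both, the probability is over the inner key.

**Claim 9.** *For each $(u,i)$ there is a set $P_{u,i}$ of size at most $L^{10}$, determined by the lists alone, with the following property. With probability at least $1-2/L$, the values of any two openings of a common handle at $(u,i)$ differ by an element of $P_{u,i}$.*

**Claim 10.** *Each $(u,i)$ has fewer than $2L^9$ rich lines. With probability at least $1-1/L$, every opening at $(u,i)$ has value $g(\tau)$ for some rich line $g$.*

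Given an inner key, decode each $a\in\mathsf{Tab}(u,\mu)$ as follows. If some opening of $a$ at $(u,i)$ has value $g(\tau)$ with $g$ rich, fix one such $g$ and let $y^{u,a}[i]$ be its slope. Otherwise let $y^{u,a}[i]=0$. This gives lists $A_u=\{y^{u,a}:a\in\mathsf{Tab}(u,\mu)\}$ of size at most $L$, which do not depend on $\omega$.

Now fix $\omega$. We require the conclusions of both claims for every pair $(u(x_k),i_k)$ in an equation of $T_\omega$. We also require two further conditions.

1. For each such pair $(u,i)$, no two rich lines $g,g'$ with different slopes satisfy $g(\tau)-g'(\tau)\in P_{u,i}$.
2. For each equation $E$, no rich lines $g_1,g_2,g_3$ for its three pairs, with slopes violating $E$, satisfy $\sum_kz_kg_k(\tau)-c\tau\in\mathsf{Eq}(\omega,E)$.

A failure of either condition puts a nonconstant affine function of $\tau$ in a set that does not depend on $\tau$. A union bound over the rich lines bounds its probability by $8L^{28}/|\mathbb F|\le1/L$ per pair or equation. So all the requirements hold except with probability $O(s/L)$.

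Suppose they hold and the new tree has a solution. By Claim 10, each opening in the solution has value $g(\tau)$ for a rich line $g$. By Claim 9 and condition 1, the slope of $g$ is the decoded coordinate of its handle. By (d) and condition 2, these slopes satisfy the old equation. Hence $y_x=y^{u(x),a_x}$ solves $T_\omega$. For each inner key, the decoded lists solve at most an $\varepsilon$ fraction of the old trees, which proves the lemma. ∎

### 4.4 From Affine Systems to Schedules

**Lemma 11.** *Consider an affine system over $\mathbb F=\mathbb F_{p^f}$ with constant depth $d$, local size $s$ and form count $\kappa$. In polynomial time one can construct a sequencing instance $\Pi$ such that:*

1. *if the system is complete, then $\mathsf{seq}(\Pi)\le2^{fd}\kappa K\,|\Pi|$;*
2. *if the system is $\frac12$-sound, then $\mathsf{seq}(\Pi)\ge L\,|\Pi|\big/\big(s(\log n)^{O(1)}\big)$.*

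*Proof.* Make each check a leaf lying below exactly $d$ unknowns, by inserting a private chain of dummy unknowns where needed. Delete all nodes with no check below them. Let $M\le s|\Omega|$ be the total number of checks.

The letters are the pairs $(u,a)$ with $u$ an object used in some check and $a\in\mathbb F$. The weight of $(u,a)$ is the number of checks that use $u$. A set of letters is thus a family of lists, and its weight is the sum of $|A_u|$ over all checks.

A *position of level $j$* is a pair $(x,\bar v)$, where $x$ has $j$ proper ancestors and $\bar v\in\mathbb F^j$ assigns their values. A set of letters *satisfies* the position if $\bar v$ can be extended to pass all checks in the subtree of $x$.

Identify $\mathbb F$ with $\{0,\dots,p-1\}^f$ through a basis over $\mathbb F_p$, and order it lexicographically. Put
$$R=2^dM,\qquad H_j=(R|\mathbb F|)^{d-j}.$$
We define a poset $\Pi(x,\bar v)$ of height $H_j$ for each position of level $j$.

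- If $x$ is the check $\Lambda+c\in A_u$, it is a single element with letter $(u,\Lambda(\bar v)+c)$.
- Otherwise, the *block* for $v\in\mathbb F$ is the disjoint union of $\Pi(x',\bar vv)$ over the children $x'$ of $x$. Go through the values $v$ in increasing order, and take $R$ copies of each block. Make every element of an earlier copy precede every element of a later one.

Let $\Pi$ be the disjoint union of the posets of all roots. An element of $\Pi$ is specified by a check and a sequence $(v_1,r_1,\dots,v_d,r_d)$ with $r_j\in[R]$. In particular $|\Pi|=MH_0$, which is polynomial in $n$.

**Completeness.** Fix lists of size at most $K$ and a solution of every tree. Consider an element whose check has the solution values $v_1^*,\dots,v_d^*$ above it. Give it the time
$$(\gamma_1,r_1,\dots,\gamma_d,r_d),\qquad \gamma_j=v_j-v_j^*\in\mathbb Z^f,$$
where the subtraction is over the integers. Order the times lexicographically.

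Two comparable elements first differ in $(v_j,r_j)$ at a common tree node. Up to that point they subtract the same solution values, so this map is a schedule. It uses at most $((2p-1)^fR)^d\le2^{fd}H_0$ times.

At a given time, an element with check $\Lambda+c\in A_u$ has a letter $(u,a)$ with $a\in A_u+\Lambda(\gamma_1,\dots,\gamma_d)$, where the $\gamma_j$ are now reduced modulo $p$. So at most $\kappa K$ letters of each object occur at that time, and their total weight is at most $\kappa KM$. This proves the first assertion.

**Soundness.** The weight of a word is the sum of the weights of its letters, counted with multiplicity. A poset *embeds* in a word if there is a strictly increasing, letter-preserving map from it to the places of the word. Listing the distinct pairs (time, letter) of an optimal schedule in order of time gives a word of weight $\mathsf{seq}(\Pi)$ and length at most $MH_0$ in which $\Pi$ embeds.

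Let $Z$ be the number of positions, and let $C=8(1+\ln R)\ln(3Z)=O(\log^2n)$. The following claim is proved in Appendix A.

**Claim 12.** *Let $\mathbf w$ be a word of length at most $2^jMH_j$, where $0\le j\le d$, and let $k\ge1$ be an integer. Some set of letters of weight at most $C^{d-j}\,\mathrm{wt}(\mathbf w)/(kH_j)$ satisfies every position of level $j$ whose poset embeds in each of $k$ disjoint intervals of $\mathbf w$.*

Taking $j=0$ and $k=1$ gives lists of weight at most $C^d\,\mathsf{seq}(\Pi)/H_0$ that solve every tree. Replace each list of size greater than $L$ by the empty list. At least half of the trees become unsolvable, and each of these contains a check whose list was replaced. The weight was therefore at least $L|\Omega|/2\ge LM/(2s)$. Hence $\mathsf{seq}(\Pi)\ge LMH_0/(2sC^d)$. ∎

## 5 Putting the Pieces Together

It remains to pass from schedules to pebblings. We prove the following lemma at the end of this section.

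**Lemma 13.** *Given a sequencing instance $\Pi$, let $X=|\Pi|$ and $Y=X\max_\sigma\mathrm{wt}(\sigma)$. In polynomial time one can construct a DAG $G$ of indegree at most two, with one sink for each maximal element of $\Pi$, such that*
$$\tfrac12XY\,\mathsf{seq}(\Pi)\le\mathsf{cc}(G)\le5XY\,\mathsf{seq}(\Pi).$$

**Theorem 14.** *There is a constant $\delta>0$ for which the following is NP-hard under deterministic polynomial-time many-one reductions. Given an integer $k$ and a DAG $G$ with $N$ nodes, indegree two and a single sink, distinguish $\mathsf{cc}(G)\le k$ from $\mathsf{cc}(G)>N^\delta k$.*

*Proof.* Put $D_0=n+1$ and $D_{i+1}=\lfloor2^{5(\log\log D_i)^2}\rfloor$ for $i=0,1,2$. All these numbers tend to infinity with $n$, and $D_1,D_2,D_3$ are $n^{o(1)}$. Moreover,
$$\log D_2=O\big((\log\log\log n)^2\big),\qquad \log D_3=O\big((\log\log\log\log n)^2\big).$$
Thus $D_3=(\log\log n)^{o(1)}$. The product $f$ of the first $D_3$ primes satisfies $f\le2^{D_3^2}=(\log n)^{o(1)}$.

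Choose a prime $p$ between $\lceil L^{30/f}\rceil$ and twice that number, and let $\mathbb F=\mathbb F_{p^f}$. Then $L^{30}\le|\mathbb F|\le4^fL^{30}\le L^{31}$. The prime and the field can be found by exhaustive search in polynomial time.

Apply Lemma 5, then Lemma 6 three times, and then Lemma 8. We obtain an affine system of depth $d\le26$, local size $s\le n^{1+o(1)}$ and constant form count. It is complete if the 1-in-3 instance is satisfiable. Otherwise it is $\varepsilon$-sound with $\varepsilon=1/n+O(s/L)\le\frac12$.

Now apply Lemma 11. Since $2^{fd}=n^{o(1)}$, its two bounds are
$$\mathsf{seq}(\Pi)\le n^{7+o(1)}|\Pi|\qquad\text{and}\qquad\mathsf{seq}(\Pi)\ge n^{9-o(1)}|\Pi|.$$
Adjoin to $\Pi$ a greatest element with a new letter of weight one, which raises $\mathsf{seq}$ by one. Lemma 13 then gives a DAG $G$ with a single sink.

Let $k$ be the resulting upper bound on $\mathsf{cc}(G)$ in the satisfiable case, which is explicitly computable. In the unsatisfiable case, $\mathsf{cc}(G)\ge n^{2-o(1)}k>nk$. We have composed a constant number of polynomial-time transformations, so $N\le n^c$ for an absolute constant $c$. Take $\delta=1/c$. ∎

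*Proof of Lemma 13.* Number the elements of $\Pi$, and discard letters that do not occur. The graph is built from two kinds of directed paths.

- Each letter $\sigma$ has $\mathrm{wt}(\sigma)X$ *supply paths*, each with $Y$ nodes.
- Each element $x$, with letter $\sigma$, has a *task path*. It consists of $X$ *join nodes*, then $\mathrm{wt}(\sigma)X$ *read nodes*, and then $Y$ *delay nodes*.

The $k$th read node of $x$ has the end of the $k$th supply path of $\sigma$ as an additional parent. If the $k$th element of $\Pi$ strictly precedes $x$, then the $k$th join node of $x$ has the end of that element's task path as an additional parent. The graph is acyclic and has the stated indegree and sinks.

**Upper bound.** An optimal schedule uses at most $\mathsf{seq}(\Pi)$ times. Give each time a phase of $4Y$ rounds, numbered from $1$. In each phase do the following.

1. For every element scheduled at that time, wait $Y$ rounds and then walk one pebble along its task path. Leave this pebble on the last node permanently. The $k$th read node is reached in round $Y+X+k$.
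2. For every letter used at that time, walk one pebble along its $k$th supply path during rounds $X+k,\dots,X+k+Y-1$, for each $k$. Then remove the pebble.

Each supply path delivers its last node just when it is needed, and all predecessor tasks finish in earlier phases. So the pebbling is legal. The supply paths cost $XY\,\mathsf{seq}(\Pi)$ in total. The task paths hold at most $X$ pebbles for at most $4Y\,\mathsf{seq}(\Pi)$ rounds.

**Lower bound.** Fix any pebbling. Every node is pebbled at some point, and the times of first pebbling increase strictly along edges. For each letter $\sigma$, select a supply path on which the pebbling spends the least, and call that amount $c_\sigma$. The total cost is at least $X\sum_\sigma\mathrm{wt}(\sigma)c_\sigma$.

For an element $x$, consider its read node attached to the selected path of its letter. Let $t(x)$ be the first round in which this node is pebbled. If $x\prec x'$, the delay nodes force $t(x')\ge t(x)+Y$. Therefore $x\mapsto\lfloor t(x)/Y\rfloor$ is a schedule.

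The end of the selected path is pebbled in round $t(x)-1$. By induction on $k$, for $0\le k<Y$, one of its last $k+1$ nodes is pebbled in round $t(x)-1-k$. The path is thus occupied throughout the $Y$ rounds before $t(x)$.

Suppose the schedule gives $n_\sigma$ distinct times to the letter $\sigma$. Taking every second time yields at least $n_\sigma/2$ disjoint intervals of this kind, so $c_\sigma\ge n_\sigma Y/2$. The cost of the pebbling is at least $\frac12XY\sum_\sigma\mathrm{wt}(\sigma)n_\sigma\ge\frac12XY\,\mathsf{seq}(\Pi)$. ∎

## References

1. J. Alwen and J. Blocki. Efficiently computing data-independent memory-hard functions. *CRYPTO*, 2016.
2. J. Alwen, J. Blocki and K. Pietrzak. Depth-robust graphs and their cumulative memory complexity. *EUROCRYPT*, 2017.
3. J. Alwen and V. Serbinenko. High parallel complexity graphs and memory-hard functions. *STOC*, 2015.
4. S. Arora and S. Safra. Probabilistic checking of proofs: a new characterization of NP. *J. ACM*, 1998.
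5. J. Blocki, S. Lee and S. Zhou. Approximating cumulative pebbling cost is Unique Games hard. *ITCS*, 2020. arXiv:1904.08078.
6. J. Blocki and S. Zhou. On the computational complexity of minimal cumulative cost graph pebbling. *Financial Cryptography*, 2018.
7. M. Blum, M. Luby and R. Rubinfeld. Self-testing/correcting with applications to numerical problems. *JCSS*, 1993.
8. J. Brakensiek, N. Huang, A. Potechin and U. Zwick. No polynomial-time 7/8-approximation algorithm for MAX SAT, assuming UGC and P ≠ NP. arXiv:2611.38240, 2026.
9. J. R. Correa, S. Fiorini and N. E. Stier-Moses. A note on the precedence-constrained class sequencing problem. *Discrete Appl. Math.* 155, 2007.
10. E. D. Demaine and Q. C. Liu. Inapproximability of the standard pebble game and hard to pebble graphs. *WADS*, 2017.
11. I. Dinur, P. Harsha and G. Kindler. Polynomially low error PCPs with polyloglog $n$ queries via modular composition. *STOC*, 2015.
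12. U. Feige and J. Kilian. Zero knowledge and the chromatic number. *JCSS*, 1998.
13. E. M. Gabidulin. Theory of codes with maximum rank distance. *Probl. Inf. Transm.*, 1985.
14. M. R. Garey and D. S. Johnson. *Computers and Intractability*. Freeman, 1979.
15. J. R. Gilbert, T. Lengauer and R. E. Tarjan. The pebbling problem is complete in polynomial space. *STOC*, 1979.
16. T. Jiang and M. Li. On the approximation of shortest common supersequences and longest common subsequences. *SIAM J. Comput.*, 1995.
17. J. Kilian. A note on efficient zero-knowledge proofs and arguments. *STOC*, 1992.
18. R. C. Merkle. A certified digital signature. *CRYPTO*, 1989.
19. N. Nisan and A. Wigderson. Hardness vs randomness. *JCSS*, 1994.
20. R. Raz, O. Reingold and S. Vadhan. Extracting all the randomness and reducing the error in Trevisan's extractors. *JCSS*, 2002.
21. T. J. Schaefer. The complexity of satisfiability problems. *STOC*, 1978.
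22. O. Svensson. Hardness of vertex deletion and project scheduling. *APPROX*, 2012.
23. C. A. Tovey. Non-approximability of precedence-constrained sequencing to minimize setups. *Discrete Appl. Math.* 134, 2004.
24. L. Trevisan. Extractors and pseudorandom generators. *J. ACM*, 2001.

## A Missing Proofs

*Proof of Claim 9.* Let $\Delta(b)=\mathsf{Tab}(u,b)-\mathsf{Tab}(u,b)$, a set of size at most $L^2$. Let $P$ consist of the elements that belong to $\Delta(b)$ for at least an $L^{-3}$ fraction of all $b$. Counting incidences gives $|P|\le L^5$. For independent uniform $b,b'$, a union bound over $\Delta(b)\setminus P$ gives
$$\Pr\big[\Delta(b)\cap\Delta(b')\not\subseteq P\big]\le L^2\cdot L^{-3}=1/L.$$

With $b=b_i(\tau)$, each of the pairs $(b,b+\mu)$ and $(\theta_ib,\theta_ib+\mu)$ is uniform in $\mathbb F^2$. Except with probability $2/L$, both corresponding intersections therefore lie in $P$.

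Take two openings of the same handle. By (a), the difference of their first entries lies in $\Delta(b)\cap\Delta(b+\mu)$. The difference of their second entries lies in $\Delta(\theta_ib)\cap\Delta(\theta_ib+\mu)$. So their values differ by an element of $P_{u,i}=P-\theta_iP$, which has size at most $L^{10}$. ∎

*Proof of Claim 10.* Abbreviate $\mathsf{Crd}(u,i,\tau)$ to $\mathsf{Crd}(\tau)$. There are at most $L|\mathbb F|$ points $(\tau,w)$ with $w\in\mathsf{Crd}(\tau)$. Distinct lines share at most one point. Hence $2L^9$ rich lines would cover at least $2L|\mathbb F|-2L^{18}>L|\mathbb F|$ of these points, which is impossible.

Call $(\tau,\tau',\lambda)$ *bad* if some $w,w',w''$ satisfy (b) and (c), but $(\tau,w)$ lies on no rich line. Fix such values for each bad triple, and let $\eta$ be the fraction of triples that are bad. It suffices to prove $\eta\le1/L$.

Draw $\lambda,\tau'',\tau'_0,\tau'_1$ independently and uniformly, and put $\tau_k=\tau''-\lambda\tau'_k$. Each triple $(\tau_k,\tau'_k,\lambda)$ is uniform. Let $\mathcal B$ be the event that both triples are bad and that their fixed values satisfy
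$$w_0+\lambda w'_0=w_1+\lambda w'_1 .$$
Given $\lambda$ and $\tau''$, the two triples are independent and identically distributed. For a bad triple, $w+\lambda w'$ lies in $\mathsf{Crd}(\tau'')-\mathsf{Lin}(i,\lambda)$, which has at most $L^2$ elements. By Cauchy–Schwarz and convexity, $\Pr[\mathcal B]\ge\eta^2/L^2$.

For an upper bound, note that $\tau'_0=\tau'_1$ has probability $1/|\mathbb F|$. Now fix distinct $\tau'_0,\tau'_1$. The pair $(\tau_0,\tau_1)$ is then uniform in $\mathbb F^2$. On $\mathcal B$ we have
$$w_1-w_0=\frac{w'_1-w'_0}{\tau'_1-\tau'_0}\,(\tau_1-\tau_0).$$
Fix $\tau_0$ as well. There are at most $L^2$ possibilities for the displayed slope and $L$ for $w_0$, giving at most $L^3$ lines through points $(\tau_0,w_0)$. For $\mathcal B$ to occur, one of these lines $g$ must be non-rich and satisfy $g(\tau_1)\in\mathsf{Crd}(\tau_1)$. Over $\tau_1$, this has probability at most $L^3\cdot L^{-8}$. Therefore
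$$\eta^2\le L^2\big(L^{-5}+L^{-30}\big)\le L^{-2}.$$
∎

*Proof of Claim 12.* We use downward induction on $j$. For $j=d$, take all letters that occur at least $k$ times in $\mathbf w$.

Let $j<d$. Cut $\mathbf w$ into at most $R|\mathbb F|/2$ consecutive *windows*, each of length at most $2^{j+1}MH_{j+1}$. For every window $\mathbf w'$ and every $k'\in[R]$, the induction hypothesis gives a set $\mathcal A(\mathbf w',k')$ for level $j+1$. The weights of all these sets sum to at most
$$(1+\ln R)\,C^{d-j-1}\,\mathrm{wt}(\mathbf w)/H_{j+1}.\tag{5}$$

Consider a position $(x,\bar v)$ of level $j$ whose poset embeds in $k$ disjoint intervals. These embeddings contain $kR|\mathbb F|$ blocks, and the blocks span pairwise disjoint intervals. Fewer than $R|\mathbb F|/2$ of them cross a cut. So at least $kR|\mathbb F|/2$ blocks lie inside windows.

Suppose a window $\mathbf w'$ contains $b$ whole blocks. Each spans at least $H_{j+1}$ places, so $b\le2^{j+1}M\le R$. These blocks are consecutive, and blocks with the same value come in runs of $R$. Hence at least $\lceil b/2\rceil$ of them have a common value $v$.

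For every $k'\le\lceil b/2\rceil$, the set $\mathcal A(\mathbf w',k')$ therefore satisfies $(x',\bar vv)$ for all children $x'$ of $x$. It follows that this set satisfies $(x,\bar v)$. Summing over windows, at least $kR|\mathbb F|/4$ of the pairs $(\mathbf w',k')$ give a set that satisfies $(x,\bar v)$.

Select each pair independently with probability $\min\{1,\,4\ln(3Z)/(kR|\mathbb F|)\}$, and take the union of the selected sets. Each position under consideration is left unsatisfied with probability at most $1/(3Z)$. By (5) and Markov's inequality, with probability at least $1/2$ the union has weight at most
$$\frac{8\ln(3Z)(1+\ln R)\,C^{d-j-1}\,\mathrm{wt}(\mathbf w)}{kR|\mathbb F|\,H_{j+1}}=\frac{C^{d-j}\,\mathrm{wt}(\mathbf w)}{kH_j}.$$
Since $\frac13+\frac12<1$, some outcome has this weight bound and satisfies all the required positions. ∎
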